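\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\pr}{\Pr(a^u)}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Damped waves beyond the pressure bound]{A spectral gap beyond the pressure bound for the damped wave equation}
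\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed manifold of negative curvature, Schenck bounded the imaginary parts of the high frequency eigenvalues of the damped wave equation by a topological pressure. We prove that this bound is never attained. In every dimension, without pinching, and for every smooth damping $a$, it can be lowered by $\exp(-C(1+\|\nabla a\|_\infty))$, where $C$ depends only on the manifold. On every such manifold the exponential dependence on $a$ is optimal. We deduce an eigenvalue expansion and an energy decay beyond the pressure line. On surfaces, we determine the exact decay rate as a function of the regularity of the data, for all rates up to the pressure.
\end{abstract}
\maketitle

\section{Introduction}

The speed at which a damped wave loses its energy depends on the geodesics that avoid the damping. Even when such geodesics exist, regular data may decay exponentially, because an unstable flow disperses the waves that follow them. In negative curvature this effect is usually measured by a topological pressure. We show that the pressure always underestimates it, and we find the size of the discrepancy in the worst case.

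Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$ with negative sectional curvature. Let $a\in C^\infty(M)$ with $a\ge0$ and $a\not\equiv0$, and consider
\begin{equation}\label{eq:dwe}
(\partial_t^2-\Delta+2a\partial_t)u=0 .
\end{equation}
Put $\cH^s=H^{1+s}\times H^s$ and $\cH=\cH^0$. The pair $(u,i\partial_tu)$ evolves on $\cH$ under the group $e^{-it\cB}$. The eigenvalues of $\cB$ are the points where $P(\tau)$ is not invertible, with
\[
\cB=\begin{pmatrix}0&1\\-\Delta&-2ia\end{pmatrix},\qquad P(\tau)=-\Delta-\tau^2-2ia\tau .
\]
They lie in the strip $-2\|a\|_\infty\le\Im\tau\le0$, and $O(R^d)$ of them have modulus at most $R$. The only real one is $0$, which is simple and corresponds to the constants \cite{Leb,Sjo}. We set
\[
\alpha(a)=\limsup_{\tau\in\Spec\cB,\ |\tau|\to\infty}\Im\tau,\qquad
G=\inf\{-\Im\tau:\tau\in\Spec\cB\setminus\{0\}\}.
\]

The energy is $E(u,t)=\frac12(\|\partial_tu\|^2+\|\nabla u\|^2)$. Let $\rho(s)$ be the supremum of the $\beta$ for which $E(u,t)\le Ce^{-\beta t}\|\omega\|_{\cH^s}^2$ holds for all Cauchy data $\omega\in\cH^s$. Lebeau \cite{Leb} proved
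\begin{equation}\label{eq:lebeau}
\rho(0)=2\min\Big(G,\ \min_\mu\int a\,d\mu\Big).
\end{equation}
Here and below, $\mu$ runs over the probability measures on the unit tangent bundle $SM$ that are invariant under the geodesic flow. In particular $\rho(0)=0$ as soon as one geodesic is undamped.

\medskip
\textbf{Dynamical quantities.} For $v\in SM$, let $\varphi^u(v)>0$ be the trace of the second fundamental form of the unstable horosphere, that is, the infinitesimal unstable Jacobian. Define
\[
a^u=-a-\tfrac12\varphi^u,\qquad \pr=\sup_\mu\Big(h_{KS}(\mu)+\int a^u\,d\mu\Big).
\]
Building on work of Anantharaman and of Nonnenmacher and Zworski \cite{NZ}, Schenck \cite{Sch1} proved that if $\pr<0$, then
\begin{equation}\label{eq:schenck}
\alpha(a)\le\pr,\qquad \rho(\kappa)\ge2\min(G,|\pr|)\quad\text{for }\kappa\ge d/2 .
\end{equation}
Other conditions for a gap, in terms of the least damped geodesics, were given by Schenck \cite{Sch2} and Nonnenmacher \cite{Non}, and Rivi\`ere \cite{Riv} obtained a gap of logarithmic size. On surfaces, $\alpha(a)<0$ for every damping, by Jin \cite{Jin} and Dyatlov, Jin and Nonnenmacher \cite{DJN}. These results apply in many cases where $\pr\ge0$, but they do not show that the first inequality in \eqref{eq:schenck} is always strict.

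In scattering theory, strict improvements of the pressure bound have been obtained by Dolgopyat's method \cite{Dol}. This was done for convex cocompact hyperbolic manifolds \cite{Nau,DJ,BLT}, and for convex obstacles, under additional hypotheses in higher dimension \cite{PS}.

\medskip
\textbf{Main results.} We measure the damping by its Dini seminorm
\[
[a]=\sum_{k\ge0}\ \sup_{\operatorname{dist}(x,y)\le e^{-k}}|a(x)-a(y)|\ \le\ 2\|\nabla a\|_\infty .
\]

\begin{thm}\label{thm:gap}\textbf{\textup{(Gap beyond the pressure)}}
There is a constant $C_M$, depending only on $M$, such that for every damping $a$,
\[
\alpha(a)\le\pr-\sigma_0(a),\qquad\text{where}\quad\sigma_0(a)=e^{-C_M(1+[a])}.
\]
More precisely, let $0\le\sigma\le\sigma_0(a)$ and $\eps>0$. If $\pr-\sigma\le\Im\tau\le1$ and $|\Re\tau|$ is large enough, then $P(\tau)$ is invertible and
\[
\|P(\tau)^{-1}\|_{L^2\to L^2}\le|\tau|^{\frac{d-3}2+C_M\sigma+\eps}.
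\]
\end{thm}

One might hope for a gain that depends only on $M$, or that decreases polynomially in a norm of $a$. This fails on every manifold.

\begin{thm}\label{thm:sharp}\textbf{\textup{(Optimality of the gain)}}
On every $M$ there are a damping $a_0$, vanishing near a closed geodesic, and a constant $C$ with the following property. For all large $R$, the damping $a=Ra_0$ satisfies $\pr<0$ and
\[
e^{-CR}\le\pr-\alpha(a)\le e^{-R/C}.
\]
\end{thm}

The resolvent bound gives a faster decay than \eqref{eq:schenck}, under a weaker condition and with a smaller loss of derivatives.

\begin{thm}\label{thm:exp}\textbf{\textup{(Eigenvalue expansion and energy decay)}}
Let $0<\sigma\le\sigma_0(a)$ and assume $\pr<\sigma$. Let $\kappa>\frac{d-1}2+C_M\sigma$; the value $\kappa=d/2$ is always allowed. Then
\[
\rho(\kappa)\ge2\min(G,\sigma-\pr)>0 .
\]
If the line $\Im\tau=\pr-\sigma$ contains no eigenvalue, then the spectral projector $\Pi$ of the eigenvalues above it has finite rank, and
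\[
\|e^{-it\cB}(1-\Pi)\omega\|_{\cH}\le Ce^{t(\pr-\sigma)}\|\omega\|_{\cH^\kappa},\qquad t\ge0 .
\]
\end{thm}

On surfaces, the loss of derivatives can be computed exactly in the whole range of rates covered by \eqref{eq:schenck}. The result extends \eqref{eq:lebeau} to $s>0$.

\begin{thm}\label{thm:surf}\textbf{\textup{(Exact decay rate on surfaces)}}
Let $d=2$ and put $\cC(s)=\min_\mu\int(a+s\varphi^u)\,d\mu$. For every $s>0$ such that $\cC(s)\le-\pr$,
\[
\rho(s)=2\min(G,\cC(s)).
\]
\end{thm}

The role of Lyapunov exponents in lower bounds for the resolvent was pointed out, in scattering theory, by Dyatlov and Waters \cite{DW}.

\begin{rem*}
Theorems \ref{thm:gap} and \ref{thm:sharp} identify the smallest possible gain, up to the constant in the exponent. We do not compute $\alpha(a)$ for a given $a$. Nor do we decide whether $\alpha(a)<0$ for every damping when $d\ge3$.
\end{rem*}

\subsection{High frequency reduction}

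By the symmetry $\tau\mapsto-\bar\tau$, it is enough to consider
\[
\tau=\lambda+i(\pr-\sigma),\qquad\lambda\to+\infty,
\]
with $\sigma$ in a bounded interval; from now on $\sigma$ may be negative. We invert $P(\tau)$ on Lagrangian states by geometrical optics up to distance $4\log\lambda$. The error is a sum of new Lagrangian states, and the triangle inequality applied to this sum gives \eqref{eq:schenck}. We show instead that the states can be regrouped so that the total amplitude gains a power of $\lambda$, and we iterate.

The gain comes from an oscillatory integral on the boundary of the universal cover, estimated in Proposition \ref{prop:canc}. This is a bound of the type proved in \cite{DJ,BLT}, for a phase which is only H\"older continuous. The closest earlier results are the transfer operator estimates for contact Anosov flows of Stoyanov and of Wu; see \cite{Wu} and the account in its Section 1.5. Smooth coordinates at the two ends of an orbit segment, polynomial approximation, and the counting of favourable rectangles all appear in \cite{Wu}. We give a complete proof because we need an explicit dependence on the measure.

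We rescale the metric so that the curvature is at most $-1$. This changes $[a]$ by a bounded factor. Constants written $C_M,c_M$ depend only on $M$. Other constants may depend on $a$, but not on $\lambda$.

\section{Lagrangian states and spectral gap}

\subsection{The universal cover and the pressure}\label{sec:cover}

Write $M=\Gamma\backslash X$ with $X$ simply connected, fix $o\in X$, and let $r(x,y)=r_y(x)$ be the distance. The \emph{projection} of a function $w$ on $X$ is $\sum_{\gamma\in\Gamma}w\circ\gamma$. We fix $\psi\in C_c^\infty(X)$, $\psi\ge0$, whose projection is $1$. We also fix $\chi\in C^\infty(\R)$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

Let $\Theta(x,y)$ be the density of the volume in polar coordinates at $y$. It is symmetric, and $N\log\Theta=\Delta r_y$, where $N=\nabla r_y$. Define
\[
b(x,y)=\Theta(x,y)^{-1/2}e^{-\int_y^xa},\qquad p(x,y)=b(x,y)\,e^{-\pr\,r(x,y)},
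\]
the integral being taken along the geodesic. With $\cL f=b^{-1}\Delta_x(bf)$, we have
\begin{equation}\label{eq:conj}
P(\tau)\big(e^{i\tau r_y}bf\big)=e^{i\tau r_y}b\,(-2i\tau Nf-\cL f).
\end{equation}
Let $\zeta(x,y,s)$ be the point at distance $s$ from $y$ on the ray through $x$. For $f$ supported in $\{r_y\ge2\}$ put $\cI f(x)=\int_0^{r(x,y)}f(\zeta(x,y,s))\,ds$, so that $N\cI f=f$. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:der}
On $\{r\ge1\}$, all derivatives of positive order of $r$, $\log\Theta$ and $\log b$ with respect to $(x,y)$ are bounded. For $0\le s\le r+1$ the derivatives of $\zeta$ are bounded, and those involving $x$ are $O(e^{-(r-s)/2})$.
\end{lem}

We use the following standard facts. Two segments whose endpoints are at bounded distance are $O(e^{-s})$-close at distance $s$ from the ends. The function $\varphi^u$ is H\"older continuous. The exponential convergence of the solutions of the Riccati equation gives
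\begin{equation}\label{eq:ric}
\log\Theta(x,y)=\int_y^x\varphi^u+h_0(v)+O(e^{-r}),\qquad r\ge1,
\end{equation}
where $v$ is the initial vector of $[y,x]$ and $h_0$ is H\"older continuous on $SM$. For pairs of points at distance at least $1$, it follows that
\begin{equation}\label{eq:dist}
p(x,y)\asymp p(x',y'),\qquad p(x,y)\asymp p(x,z)\,p(z,y),
\end{equation}
when $x',y',z$ are at bounded distance from $x$, $y$ and $[x,y]$ respectively. The implied constants are at most $e^{C_M(1+[a])}$. Indeed $\|a+\pr\|_\infty\le C_M(1+[a])$, and the differences of $a$ along exponentially close segments add up to at most $C_M[a]$.

Let $(\xi|\eta)$ be the Gromov product at $o$ of $\xi,\eta\in\partial X$. We give $\partial X$ the metric $\varrho=e^{-(\xi|\eta)}$ of \cite{Bou}, and set $\theta(\xi,\eta)=-2(\xi|\eta)$. For $r(o,z)\ge1$, let $\xi_z$ be the endpoint of the ray from $o$ through $z$, and let $S(z)$ be the ball of centre $\xi_z$ and radius $e^{-r(o,z)}$.

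We take two results from \cite[Chapters 3 and 6]{PPS}. First, in view of \eqref{eq:ric},
\begin{equation}\label{eq:crit}
\pr=\limsup_{n\to\infty}\frac1n\log\sum_{n\le r(o,\gamma o)<n+1}b(o,\gamma o).
\end{equation}
Second, there is a $\Gamma$-equivariant family $(\nu_x)_{x\in X}$ of finite nonzero measures on $\partial X$ with
\[
\frac{d\nu_y}{d\nu_x}(\xi)=\lim_{z\to\xi}\exp\Big(\int_y^z(a^u-\pr)-\int_x^z(a^u-\pr)\Big).
\]
We normalize $\nu=\nu_o$ to be a probability. The shadow lemma holds in the form
\begin{equation}\label{eq:shadow}
\nu(S(z))\asymp p(o,z),\qquad\text{with constants at most }e^{C_M(1+[a])}.
\end{equation}
To check the constants, note that $d\nu/d\nu_z\asymp p(o,z)$ on $S(z)$, and that $\nu_z(\partial X)\asymp1$ by cocompactness. Seen from $z$, the set $S(z)$ contains a ball of fixed radius. By minimality of the action on $\partial X$ and compactness, at most $C_M$ translates of it cover $\partial X$, under elements moving $z$ by at most $C_M$. Hence $\nu_z(S(z))\asymp1$. Each comparison costs a factor $e^{C_M(1+[a])}$.

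By \eqref{eq:dist} and \eqref{eq:shadow}, the measure $\nu$ is doubling:
\begin{equation}\label{eq:doub}
\nu(B(\xi,2\delta))\le\Lambda\,\nu(B(\xi,\delta))\quad\text{for all }\xi,\delta,
\end{equation}
with $\Lambda=e^{C_M(1+[a])}$. The balls $S(\gamma x)$ with $r(o,\gamma x)\in[t,t+1]$ have bounded overlap. Therefore
\begin{equation}\label{eq:sum}
\sum_{\gamma:\ t\le r(z,\gamma x)\le t+1}p(z,\gamma x)\le C,\qquad x,z\in X,\ t\ge1 .
\end{equation}
The key estimate is the following. Its proof occupies Section \ref{sec:canc}.

\begin{prop}\label{prop:canc}\textbf{\textup{(Cancellation estimate)}}
For each $c_0>0$ there is $C=C(M,c_0)$ with the following property. Let $\nu$ be any probability on $\partial X$ satisfying \eqref{eq:doub} with some $\Lambda\ge2$, and put $\beta=\Lambda^{-C}$. Then, for $\lambda$ large,
\[
\Big|\iint e^{i\lambda\theta(\xi,\eta)}f_1(\xi)f_2(\eta)\,d\nu(\xi)\,d\nu(\eta)\Big|\le\lambda^{-\beta}
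\]
for all Borel functions $f_1,f_2$ bounded by $1$ whose supports are at distance at least $c_0$.
\end{prop}

\subsection{One step of the parametrix}

An \emph{elementary state} is a function $fe^{i\lambda r_y}$ on $X$, where $f$ is smooth, supported in $\{r_y\ge2\}$, and $\operatorname{diam}\supp f\le\operatorname{diam}\supp\psi$. If $u$ is a finite sum of projections of elementary states $f_je^{i\lambda r_{y_j}}$, let $\nn u_k$ be the infimum of $\sum_j\|f_j\|_{C^k}$ over all such decompositions. Clearly $\|u\|_{L^2}\le C\nn u_0$.

\begin{prop}\label{prop:step}
There is $\beta_1\ge e^{-C_M(1+[a])}$ such that for every $k$ there is $k'$ with the following property. For every finite sum $u$ as above, there is $v\in C^\infty(M)$ with
\[
\|v\|_{L^2}\le C\lambda^{4\sigma_+-1}(\log\lambda)\,\nn u_{k'},\qquad
\nn{u-P(\tau)v}_k\le C\lambda^{4\sigma_+-\beta_1}\nn u_{k'} .
\]
\end{prop}

\begin{proof}
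Take $k'=2k+2d+2$. It suffices to treat one state $fe^{i\lambda r_y}$ with $\|f\|_{C^{k'}}\le1$.

\emph{Propagation.} Pick $z\in\supp f$, and put $r_1=r(y,z)$, $t=4\log\lambda$ and
\[
E_y=e^{i\lambda r_y}e^{\sigma(r_y-r_1)}\,p(\cdot,y)/p(z,y).
\]
This is a constant multiple of $e^{i\tau r_y}b$. Write the state as $E_yf_0$ and set $F=\cI f_0$. By Lemma \ref{lem:der}, $F$ is bounded in $C^{k'}$. On its support, $|E_y|\le Ce^{\sigma r_z}p(\cdot,z)$ where $r_z\ge1$, by \eqref{eq:dist}. Let $\chi_t=\chi(r_y-r_1-t)$ and $\tilde v=(-2i\tau)^{-1}E_y\chi_tF$. By \eqref{eq:conj},
\[
P(\tau)\tilde v=E_yf_0+w+(2i\tau)^{-1}E_y\cL(\chi_tF),\qquad w=E_y\,\chi'(r_y-r_1-t)\,F .
\]
By \eqref{eq:sum}, the projection $v$ of $\tilde v$ satisfies the first estimate. We cut the last term into elementary states with the functions $\psi\circ\gamma$. By \eqref{eq:sum} again, its projection has norm $\nn\cdot_k$ at most $C\lambda^{4\sigma_+-1}\log\lambda$. It remains to treat $w$.

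\emph{Regrouping.} The functions $w$ and $\psi(x)\sum_\gamma w(\gamma x)$ have the same projection. For each $\gamma$ that contributes, let $m_\gamma\in[y,\gamma o]$ be the point at distance $r_1+t/2$ from $y$. Insert $1=\sum_{h\in\Gamma}\psi(hm_\gamma)$ and put $g=h\gamma$. Then
\begin{equation}\label{eq:wg}
\psi(x)\sum_\gamma w(\gamma x)=\sum_gw_g(x),\qquad w_g(x)=\psi(x)\sum_h\psi(hm_{h^{-1}g})\,w(h^{-1}gx).
\end{equation}
In a nonzero term, the segment $[hy,gx]$ passes at bounded distance from $hz$ and from $o$. Hence we may restrict $g$ and $h$ to
\begin{align*}
\Gamma_1&=\{g:|r(o,go)-t/2|\le C_M\},\\
\Gamma_2&=\{h:|r(o,hz)-t/2|\le C_M,\ \operatorname{dist}(hz,[hy,o])\le C_M\}.
\end{align*}
Put $p_g=p(o,go)$ and $q_h=p(o,hz)$. The sums $\sum_{\Gamma_1}p_g$ and $\sum_{\Gamma_2}q_h$ are bounded, by \eqref{eq:sum}. The term $(g,h)$ in \eqref{eq:wg} is $e^{i\lambda r(gx,hy)}$ times an amplitude of $C^{k'}$ norm $O(\lambda^{4\sigma}p_gq_h)$.

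For a nonzero term, the function $x\mapsto r(gx,hy)-r(gx,o)$ has gradient $O(e^{-t/2})$ near $\supp\psi$. Its higher derivatives are bounded, so by interpolation they are $O(e^{-t/4})=O(\lambda^{-1})$. Consequently each $w_g$ is a single elementary state:
\begin{equation}\label{eq:fg}
w_g=f_g\,e^{i\lambda r_{g^{-1}o}},\qquad\|f_g\|_{C^{k'}}\le C\lambda^{4\sigma}p_g .
\end{equation}

\emph{Cancellation.} We claim that, uniformly in $x$,
\begin{equation}\label{eq:claim}
\sum_g|w_g(x)|\le C\lambda^{4\sigma-2\beta_1}.
\end{equation}
Fix $x\in\supp\psi$. The numbers $s_g=r(o,gx)-t/2$ and $s'_h=r(o,hy)-r_1-t/2$ are bounded. The term $(g,h)$ vanishes unless $\varrho(\xi_{go},\xi_{hz})\ge2c_0$, for some $c_0=c_M$. When these two points are separated in this way, we have
\begin{equation}\label{eq:phase}
r(gx,hy)-r_1-t=s_g+s'_h+\theta(\xi,\eta)+O(\lambda^{-2}),\qquad\xi\in S(go),\ \eta\in S(hz).
\end{equation}
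Indeed, the gradient of $r(x',y')-r(o,x')-r(o,y')$ in $x'$ is $O(e^{-r(o,x')})$ as long as $[x',y']$ passes at bounded distance from $o$, and likewise in $y'$. We move $gx$ and $hy$ radially to distance $t/2$ from $o$, then by a bounded distance to the rays $[o,\xi)$ and $[o,\eta)$, and then to infinity.

Up to errors $O(\lambda^{-c_M})$, the other factors of the term are described as follows.
\begin{itemize}
\item The point $hm_{h^{-1}g}$ is the point of the geodesic $(\xi_{hz},\xi_{go})$ at which the Busemann function of $\xi_{hz}$, normalized at $o$, equals $-s'_h$.
\item $F(h^{-1}gx)=F(h^{-1}o)$. This holds because $F$ is constant along rays beyond $\supp f$, and its gradient near $h^{-1}o$ is $O(e^{-t/4})$.
\item The quotient $p(gx,hy)/\big(p(gx,o)p(o,hy)\big)$ is a H\"older function of $(\xi_{go},\xi_{hz})$. This follows from \eqref{eq:ric} and the exponential convergence of asymptotic geodesics.
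\end{itemize}
Thus, for all $(g,h)\in\Gamma_1\times\Gamma_2$, the term equals
\[
\lambda^{4\sigma}p_gq_h\Big(A_gB_h\,H(\xi_{go},s_g;\xi_{hz},s'_h)+O(\lambda^{-c_M})\Big)e^{i\lambda r(gx,hy)} .
\]
Here $A_g$ and $B_h$ are bounded, and $H$ vanishes where $\varrho<2c_0$. The function $H$ is H\"older continuous, with an exponent $c_M$ that does not depend on $a$, since $a$ is Lipschitz.

Partition $\partial X\times[-C_M,C_M]$ into at most $\delta^{-C_M}$ cells of diameter at most $\delta$. Replacing $H$ by a constant on each pair of cells costs $O(\lambda^{4\sigma}\delta^{c_M})$ in total. For a pair of cells on which this constant is nonzero, we must bound
\[
\sum_{g,h}c_g\,p_gA_g\,q_hB_h\,e^{i\lambda r(gx,hy)}
\]
for arbitrary $|c_g|\le1$, with $g$ and $h$ restricted to the two cells. By \eqref{eq:phase}, this is, up to a unimodular factor and $O(\lambda^{-1})$, the integral of Proposition \ref{prop:canc} with
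\[
f_1=\sum_g\frac{c_g\,p_gA_ge^{i\lambda s_g}}{\nu(S(go))}\mathbf 1_{S(go)},\qquad
f_2=\sum_h\frac{q_hB_he^{i\lambda s'_h}}{\nu(S(hz))}\mathbf 1_{S(hz)} .
\]
These functions are bounded, by \eqref{eq:shadow} and bounded overlap. Their supports are $c_0$-separated when $\delta$ is small. So the left side of \eqref{eq:claim} is at most
\[
C\lambda^{4\sigma}\big(\delta^{-2C_M}\lambda^{-\beta}+\delta^{c_M}+\lambda^{-c_M}\big).
\]
Taking $\delta=\lambda^{-\beta/(4C_M)}$ gives \eqref{eq:claim} with $\beta_1=c_M\beta\le\frac12$. By \eqref{eq:doub}, $\beta_1\ge e^{-C_M(1+[a])}$.

Finally $\|f_g\|_{C^k}\le C\|f_g\|_{L^1}^{1/2}\|f_g\|_{C^{k'}}^{1/2}$, as one sees by Fourier transformation. With \eqref{eq:fg}, \eqref{eq:claim} and the Cauchy--Schwarz inequality, this gives $\sum_g\|f_g\|_{C^k}\le C\lambda^{4\sigma-\beta_1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}\label{sec:proofgap}

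Let $W(t)f$ be the solution of \eqref{eq:dwe} with $u(0)=0$ and $\partial_tu(0)=f$. Its kernel on $M$ is the projection of its kernel on $X$, which is supported in $\{r\le t\}$. By Hadamard's construction \cite[Chapter 2]{BGP}, for $t>0$ the kernel on $X$ is a classical conormal distribution to $\{t=r\}$. Its leading term is a nonzero constant times $b(x,y)$ times the homogeneous Riesz distribution of degree $\frac{1-d}2$ in $t-r$.

Put $\cR_0=\int_0^\infty\chi(t-3)e^{it\tau}W(t)\,dt$. An integration by parts gives $\|\cR_0\|\le C\lambda^{-1}$. Moreover $P(\tau)\cR_0=1+\cE$, where
\[
\cE=\int e^{it\tau}\big(\chi''(t-3)+2\chi'(t-3)(\partial_t+a)\big)W(t)\,dt .
\]
Modulo $O(\lambda^{-\infty})$, the kernel of $\cE$ is therefore the projection of
\begin{equation}\label{eq:E}
\lambda^{\frac{d-1}2}e^{i\tau r}\,b\,f(x,y),
\end{equation}
with $f$ bounded in $C^\infty$ and supported in $\{2\le r\le5\}$.

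Assume $\sigma\le\beta_1/8$, and fix $n$ with $n\beta_1/2>d$. Choose $k$ large enough that $n$ successive applications of Proposition \ref{prop:step} lead from $\nn\cdot_k$ to $\nn\cdot_0$. Let $u\in L^2(M)$. Replacing the kernel \eqref{eq:E} by a piecewise constant function of $y$, we approximate $\cE u$, within $\frac14\|u\|$, by a finite sum of elementary states of norm $\nn\cdot_k\le C\lambda^{\frac{d-1}2}\|u\|$. Each application of the proposition multiplies the norm of the error by $C\lambda^{-\beta_1/2}$. For $\lambda$ large we obtain $v\in H^2$ with
\[
\|u-P(\tau)v\|\le\tfrac12\|u\|,\qquad\|v\|\le C\lambda^{\frac{d-3}2+4\sigma_+}(\log\lambda)\|u\| .
\]
Iterating, we see that $P(\tau):H^2\to L^2$ is onto, with solutions obeying a bound of the same form. It is Fredholm of index zero, hence invertible. This proves Theorem \ref{thm:gap}.\qed

\section{Eigenvalue expansion and energy decay}

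\subsection{From the resolvent to the expansion}

The argument is classical; compare \cite{Sch1}.

\begin{lem}\label{lem:decay}
Let $\gamma>0$ and $\kappa\ge0$. Assume that $\|P(\tau)^{-1}\|\le C|\tau|^{\kappa-1}$ for $-\gamma\le\Im\tau\le1$ and $|\Re\tau|$ large, and that no eigenvalue has $\Im\tau=-\gamma$. Let $\Pi$ be the spectral projector of the eigenvalues with $\Im\tau>-\gamma$. Then $\|e^{-it\cB}(1-\Pi)\|_{\cH^\kappa\to\cH}\le Ce^{-\gamma t}$.
\end{lem}

\begin{proof}
Write $\cR=P(\tau)^{-1}$. By the equation and duality, $\cR$ is $O(|\tau|^{\kappa-1+j+l})$ from $H^{-j}$ to $H^l$ for $j,l\in\{0,1\}$. Since
\[
(\tau-\cB)^{-1}(f_0,f_1)=\big(\tau^{-1}(f_0+\cR\Delta f_0)-\cR f_1,\ \cR\Delta f_0-\tau\cR f_1\big),
\]
the resolvent of $\cB$ is $O(|\tau|^\kappa)$ on $\cH$. The identity $(\tau-\cB)^{-1}=\tau^{-1}+\tau^{-1}(\tau-\cB)^{-1}\cB$ shows that it is $O(|\tau|^{\kappa-n})$ from $\cH^n$ to $\cH$ for integers $n\le\kappa+1$. By interpolation, $(\tau-\cB)^{-1}(1-\Pi):\cH^\kappa\to\cH$ is bounded on the half-plane $\Im\tau\ge-\gamma$, where it is also holomorphic.

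Let $\mathbf u(t)=e^{-it\cB}(1-\Pi)\omega$. Then $(\partial_t+i\cB)((1-\chi)\mathbf u)=-\chi'\mathbf u$. The right side is supported in $[0,1]$ and is bounded in $\cH^\kappa$ by $C\|\omega\|_{\cH^\kappa}$. The Paley--Wiener and Plancherel theorems give $\int_1^\infty e^{2\gamma t}\|\mathbf u\|_\cH^2\,dt\le C\|\omega\|^2_{\cH^\kappa}$. We conclude with $\|\mathbf u(t)\|_\cH^2\le C\int_{t-1}^t\|\mathbf u\|_\cH^2$.
\end{proof}

With Theorem \ref{thm:gap}, this proves the expansion in Theorem \ref{thm:exp}. The eigenvalue $0$ carries no energy, and only finitely many other eigenvalues lie above the line. The bound on $\rho(\kappa)$ follows, after an arbitrarily small decrease of $\sigma$ if the line contains an eigenvalue. Finally $\kappa=d/2$ is allowed because $C_M\sigma_0(a)\le C_Me^{-C_M}<\frac12$.

\subsection{The sharp resolvent estimate on surfaces}

Let $d=2$, and let $s$ be as in Theorem \ref{thm:surf}. The function $\cC$ is continuous and strictly increasing, and $\cC(\frac12)\ge-\pr$. Hence $s\le\frac12$. Let $0<\gamma<\cC(s)$, and choose $s'\in(0,s)$ with $\gamma<\cC(s')$. We prove that for every $\eps>0$,
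\begin{equation}\label{eq:ressurf}
\|P(\tau)^{-1}\|\le C\lambda^{s'-1+\eps},\qquad-\gamma\le\Im\tau\le1 .
\end{equation}
By Lemma \ref{lem:decay}, this gives $\rho(s)\ge2\min(G,\cC(s))$.

Put $w=e^{\gamma r}b$. All ergodic averages of $\gamma-a-s'\varphi^u$ are negative, so its integrals along segments are bounded above. Also $\gamma<-\pr$. By \eqref{eq:ric} and \eqref{eq:sum},
\begin{equation}\label{eq:w}
w\le C\Theta^{s'-\frac12}\ \text{ on }\{r\ge1\},\qquad\sum_{g:\ r(z,gx)\ge t}w(z,gx)\le Ce^{-ct}\ \text{ for }t\ge1 .
\end{equation}
With $f$ as in \eqref{eq:E}, let $\cR_1$ be the operator whose kernel is the projection of $\lambda^{1/2}(2i\tau)^{-1}e^{i\tau r}b\,\cI f$. By \eqref{eq:conj} and \eqref{eq:w}, $P(\tau)(\cR_0+\cR_1)=1+O(\lambda^{-1/2})$. So it suffices to bound $\cR_1$. After inserting $\psi(x)\psi(y)$, this amounts to bounding $\sum_{g\in\Gamma}T_g$, where $T_g$ has kernel
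\[
\lambda^{-1/2}w_g\,e^{i\lambda r(x,gy)}A_g(x,y).
\]
Here $w_g=w(o,go)$, and $A_g$ is bounded in $C^\infty$ and supported in $(\supp\psi)^2\cap\{r(x,gy)\ge2\}$. We put $\Theta_g=\Theta(o,go)$. If $r(o,go)<1$, we set $w_g=\Theta_g=1$ instead.

On a surface,
\begin{equation}\label{eq:mixed}
\nabla_x\nabla_yr=\pm\,\Theta^{-1}\,n_x\otimes n_y,
\end{equation}
where $n_x,n_y$ are unit normals to $[x,y]$. Localize $T_g$ to small balls and freeze the variables along the geodesic. Up to functions of one variable, the phase becomes $\lambda\Theta_g^{-1}$ times a function bounded in $C^\infty$ whose mixed derivative is bounded below. H\"ormander's $L^2$ estimate \cite{Hor} and the trivial bound give
\[
\|T_g\|\le t_g:=C\lambda^{-1/2}w_g\min\big(1,(\Theta_g/\lambda)^{1/2}\big).
\]
We group the $g$ into classes $2^j\le\Theta_g<2^{j+1}$. By \eqref{eq:w}, only $O(\log\lambda)$ classes matter, and they have $O(\lambda^C)$ elements. Fix one and put $\delta=\lambda^\eps\max(2^{-j},\lambda^{-1})$. For $g,g'$ in the class, let $\vartheta(g,g')$ be the angle at $o$ between $go$ and $g'o$.

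We claim that $T_g^*T_{g'}=O(\lambda^{-\infty})$ if $\vartheta=\vartheta(g,g')>\delta$. Join $gy$ to $g'y'$ by two radial segments and an arc of a large circle centred at $o$, and integrate \eqref{eq:mixed} along this path. The radial parts change $\nabla_xr$ by $O(2^{-j})$ in $C^\infty$. On the circle, arclength is $\Theta(o,\cdot)$ times the angle at $o$, and $\Theta(x,\cdot)\asymp\Theta(o,\cdot)$. So, as a function of that angle, the unit vector $\nabla_xr$ is a diffeomorphism of the circle with derivative $\asymp1$, and this derivative is bounded in $C^\infty$ with respect to $x$. Thus $x\mapsto r(x,g'y')-r(x,gy)$ has gradient $\asymp\vartheta$ and higher derivatives $O(\vartheta)$. Since $\lambda\vartheta\ge\lambda^\eps$, the claim follows by integration by parts.

Next,
\begin{equation}\label{eq:sector}
\sum_{g':\ \vartheta(g,g')\le\delta}w_{g'}\le C\delta^{\frac12-s'} .
\end{equation}
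This is clear unless $\delta$ is small. In that case take $z\in[o,go]$ with $\Theta(o,z)=c/\delta$, where $c$ is a small constant. All the segments $[o,g'o]$ concerned pass within distance $1$ of $z$. Hence $w_{g'}\le Cw(o,z)w(z,g'o)$, and \eqref{eq:w} applies.

The same two statements hold for $T_gT_{g'}^*$, with $g,g'$ replaced by their inverses. The proof of the Cotlar--Stein lemma bounds $\|\sum T_g\|^2$ by the product of the $\ell^2$ operator norms of the matrices $(\|T_g^*T_{g'}\|^{1/2})$ and $(\|T_gT_{g'}^*\|^{1/2})$. We discard the negligible entries, bound the others by $(t_gt_{g'})^{1/2}$, and apply Schur's test with weights $t_g^{1/2}$. By \eqref{eq:sector}, the sum over the class has norm at most
\[
C\lambda^{-1/2}\delta^{\frac12-s'}\min\big(1,(2^j/\lambda)^{1/2}\big)+O(\lambda^{-\infty})\le C\lambda^{s'-1+\eps/2}.
\]
Summing over the classes proves \eqref{eq:ressurf}.

\subsection{End of the proof of Theorem \ref{thm:surf}}

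The eigenmodes show that $\rho(s)\le2G$. Measures carried by closed geodesics are dense among the invariant probabilities \cite{Sig}. So it remains to prove that $\rho(s)\le2(\bar a+s\bar\varphi)$, where $\bar a$ and $\bar\varphi$ are the means of $a$ and $\varphi^u$ on a closed geodesic. By \eqref{eq:ric} and the symmetry of $\Theta$, the mean $\bar\varphi$ does not depend on the orientation.

Lift the geodesic to $X$, and take Fermi coordinates $(r,z)$ about an orthogonal geodesic. The metric is $dr^2+\Theta^2dz^2$ and the lift is $\{z=0\}$. Put $b=\Theta^{-1/2}\exp(-\int_0^ra)$ and $N=\partial_r$, and define $\cL$ as before. Lemma \ref{lem:der} remains valid for these functions; see Appendix \ref{app}. A formal series $e^{i\lambda(r-t)}b\sum\lambda^{-k}f_k$ solves \eqref{eq:dwe} if
\begin{equation}\label{eq:transport}
(\partial_t+N)f_0=0,\qquad2i(\partial_t+N)f_k=(\partial_t^2+2a\partial_t-\cL)f_{k-1}.
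\end{equation}
Let $\phi$ be a bump function with small support, and let $\delta=\lambda^{-\frac12+\eps}$. We take $f_0=\phi(r-t)\phi(z/\delta)$, and $f_k|_{t=0}=0$ for $k\ge1$. The derivatives of order $j$ of $f_k$ are $O(\delta^{-2k-j}(1+|t|)^{k})$. Since $\lambda\delta^2=\lambda^{2\eps}$, a long enough partial sum $u$ solves \eqref{eq:dwe} up to any prescribed power of $\lambda^{-1}$, for $|t|\le C\log\lambda$.

Let $t_1=\bar\varphi^{-1}\log(c/\delta)$ with $c$ small. For $|t|\le t_1$, the support of $u(t)$ has width $O(\delta e^{\bar\varphi|t|})$. It therefore projects injectively to $M$, and on it $\int_0^ra=\bar at+O(1)$. Hence
\[
E(u,t)^{1/2}\asymp\lambda\delta^{1/2}e^{-\bar at},\qquad\|(u,i\partial_tu)(t)\|_{\cH^s}\le C\lambda^{1+s}\delta^{1/2}e^{-\bar at}.
\]
By Duhamel's formula, the exact solution with the same data at time $-t_1$ has comparable energy at time $t_1$. For $\beta<\rho(s)$ this yields $e^{-2\bar at_1}\le C\lambda^se^{-\beta t_1}$. Letting $\lambda\to\infty$ and then $\eps\to0$, we get $\beta\le2(\bar a+s\bar\varphi)$.\qed

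\section{Eigenvalues near the pressure line}

We now prove Theorem \ref{thm:sharp}. The use of positivity in an averaged trace formula follows Jakobson and Naud \cite{JN}; see also \cite{Ana} for twisted Laplacians.

\begin{prop}\label{prop:lower}
Let $A$ be the mean of $a^u$ on a closed geodesic. Then
\[
\pr-\alpha(a)\le(3d+1)(\pr-A).
\]
\end{prop}

\begin{proof}
Let $\sigma<\pr-\alpha(a)$, and let $\delta>\pr-A\ge0$. Fix $\phi\in C_c^\infty((-1,1))$ with $\phi\ge0$ and $\phi(0)=1$. The operator $\int\phi(s)e^{i\lambda s}e^{-i(t+s)\cB}ds$ is smoothing. By Lidskii's theorem, its trace is
\[
Z(\lambda,t)=\sum_{\tau\in\Spec\cB}e^{-it\tau}\hat\phi(\tau-\lambda),
\]
with multiplicities. We work in the range $4\le t\le T\log\lambda$, where $T$ is fixed but arbitrary. Only finitely many eigenvalues lie above the line $\Im\tau=\pr-\sigma$, so
\begin{equation}\label{eq:spec}
|Z(\lambda,t)|\le C\lambda^de^{t(\pr-\sigma)}+O(\lambda^{-\infty}).
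\end{equation}

Let $u(t,x,y)$ be the kernel on $X$ of $\int\phi(s)e^{i\lambda s}W(t+s)\,ds$. The diagonal entries of $e^{-it\cB}$ are $\partial_tW+2Wa$ and $\partial_tW$. Therefore
\[
Z(\lambda,t)=2\sum_\gamma\int\psi(x)\,(\partial_t+a(x))\,u(t,\gamma x,x)\,dx .
\]
For $t\in[4,5]$, the description of $W$ in Section \ref{sec:proofgap} gives
\[
u\sim\lambda^{\frac{d-3}2}e^{i\lambda(r-t)}\,b\sum_{k\ge0}\lambda^{-k}f_k,\qquad f_0=c_d\,\phi(r-t),\quad c_d\ne0,
\]
with $f_k$ supported in $|r-t|\le1$. We continue the $f_k$ to all $t\ge4$ by \eqref{eq:transport}. By Lemma \ref{lem:der}, all their derivatives in $(t,x,y)$ grow at most polynomially in $t$.

The projection of the sum of the first $K$ terms solves \eqref{eq:dwe} up to $O_K(\lambda^{C-K}t^{C_K}e^{Ct})$ in $H^d(M)$, uniformly in $y$, where $C$ does not depend on $K$. By energy estimates and Sobolev embedding, we may use this sum in the formula for $Z$. If $K$ is large in terms of $T$, the error is smaller than any prescribed power of $\lambda^{-1}$.

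The phase $x\mapsto r(\gamma x,x)$ is convex, with bounded derivatives. It is critical exactly on the axis of $\gamma$, where it equals the translation length $\ell_\gamma$. Its normal Hessian there is at least $2-O(e^{-t})$. By convexity, its gradient is at least $c\min(1,\operatorname{dist}(x,\text{axis}))$. Thus stationary phase in the $d-1$ normal variables applies uniformly in $\gamma$. With \eqref{eq:sum}, it gives, for $t$ large,
\begin{equation}\label{eq:geom}
Z(\lambda,t)=c_d'\,\Sigma(\lambda)+O(\lambda^{-1}t^Ce^{t\pr}),\qquad\Sigma(\lambda)=\sum_\gamma m_\gamma e^{i\lambda(\ell_\gamma-t)},
\end{equation}
where $c'_d\ne0$ and
\[
m_\gamma=\phi(\ell_\gamma-t)\int_{\text{axis}}\psi(x)\,b(\gamma x,x)\,(\det\text{normal Hessian})^{-1/2}\,dx\ \ge0 .
\]
Moreover $\sum m_\gamma\le Ce^{t\pr}$.

Let $t$ tend to infinity through multiples of the length of the given geodesic. A lift of it that meets $\{\psi>0\}$ provides a term with $\ell_\gamma=t$ and $m_\gamma\ge ce^{tA}$. Put $\lambda_1=e^{3\delta t}$. Since the Fej\'er kernel is nonnegative,
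\[
ce^{tA}\le\frac1{\lambda_1}\int_{-\lambda_1}^{\lambda_1}\Big(1-\frac{|\lambda|}{\lambda_1}\Big)\Sigma(\lambda)\,d\lambda\le\frac2{\lambda_1}\int_0^{\lambda_1}|\Sigma(\lambda)|\,d\lambda .
\]
We use $|\Sigma|\le Ce^{t\pr}$ for $\lambda\le\lambda_1^{1/2}$, and \eqref{eq:spec} and \eqref{eq:geom} for larger $\lambda$. This gives
\[
ce^{-\delta t}\le Ce^{(3d\delta-\sigma)t}+Ct^Ce^{-3\delta t/2}.
\]
Hence $\sigma\le(3d+1)\delta$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Take a simple closed geodesic, for instance a shortest one, and let $\bar\varphi$ be the mean of $\varphi^u$ on it. Let $U\subset SM$ be a neighbourhood of the two corresponding orbits. We take $U$ so small that a geodesic of $X$ whose tangent vector projects into $U$ at consecutive integer times stays close to a single oriented lift during these times. Let $a_0\ge0$ be smooth, with zero set a thin closed tube around the geodesic. If the tube is thin enough, the integral of $a_0$ over any unit segment with initial vector outside $U$ is at least some $c>0$. In what follows, constants do not depend on $R$.

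For $\gamma$ with $n\le r(o,\gamma o)<n+1$, let $S\subset\{0,\dots,n-1\}$ be the set of integer times at which the tangent vector of $[o,\gamma o]$ is outside $U$. A given $S$ arises from at most $C^{|S|+1}$ elements $\gamma$. To see this, follow the segment by nearby points of $\Gamma o$. There are boundedly many choices at each time in $S$. There are also boundedly many for each maximal run outside $S$, since the run follows one lift for a known time.

On each run the integral of $\varphi^u-\bar\varphi$ is bounded. For $a=Ra_0$ it follows that $b(o,\gamma o)\le C^{|S|+1}e^{-cR|S|}e^{-n\bar\varphi/2}$. Summing over $S$, we get
\[
\sum_{n\le r(o,\gamma o)<n+1}b(o,\gamma o)\le Ce^{-n\bar\varphi/2}(1+Ce^{-cR})^n .
\]
By \eqref{eq:crit}, $\pr\le-\bar\varphi/2+Ce^{-cR}$, which is negative for $R$ large. Proposition \ref{prop:lower} with $A=-\bar\varphi/2$ gives the upper bound in the theorem. The lower bound is Theorem \ref{thm:gap}.
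\end{proof}

\section{Cancellation estimate}\label{sec:canc}

This section proves Proposition \ref{prop:canc}. Constants here may depend on $M$ and $c_0$, but not on $\nu$.

By \cite{HK}, for a large fixed $L$ there is a nested sequence of finite Borel partitions of $\partial X$ with the following property. Each element of the $k$-th partition lies between two concentric balls of radii $ce^{-Lk}$ and $Ce^{-Lk}$. We call it a \emph{cube} of generation $k$. By \eqref{eq:doub}, a cube has at least $\Lambda^{-C}$ times the measure of its parent.

\subsection{Cancellation from many rectangles}

Let $I_*,J_*$ be cubes, and let $\Phi$ be a uniformly continuous real function on $I_*\times J_*$. For cubes $I\subset I_*$ and $J\subset J_*$, let $\Omega(I,J)$ be the supremum of the absolute value of
\[
\Phi[\xi,\xi';\eta,\eta']=\Phi(\xi,\eta)-\Phi(\xi',\eta)-\Phi(\xi,\eta')+\Phi(\xi',\eta')
\]
over $\xi,\xi'\in I$ and $\eta,\eta'\in J$. Fix $0<\eps_0\le1\le A$. Let $\cP_J$ be the partition of $I_*$ into the cubes of least generation with $\Omega(I,J)\le\eps_0$. We call $I\times J$ \emph{good} if $I\in\cP_J$ and
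\[
\Omega(I,J)\ge A^{-1},\qquad\Omega(I',J)\le Ae^{-j},\qquad\Omega(I,J')\le Ae^{-j},
\]
for all $j\ge0$ and all $j$-th descendants $I'$ of $I$ and $J'$ of $J$.

\begin{lem}\label{lem:tree}
Suppose that each point of $I_*\times J_*$ lies in at least $n$ good rectangles, whose second sides have distinct and uniformly bounded generations. Then, for $|f_1|,|f_2|\le1$,
\[
\Big|\iint_{I_*\times J_*}e^{i\Phi}f_1f_2\,d\nu\,d\nu\Big|\le e^{-\kappa n}\nu(I_*)\nu(J_*),\qquad\kappa=\Lambda^{-C(A)} .
\]
\end{lem}

\begin{proof}
We normalize the measures on $I_*$ and $J_*$. Let $J_l(\eta)$ be the $l$-th descendant of $J_*$ containing $\eta$. Let $U_l(\xi,\eta)$ be the mean of $e^{i\Phi(\xi,\cdot)}f_2$ over $J_l(\eta)$, and put $V_l=U_{l+1}-U_l$. It suffices to show that $\iint|U_0|^2\le e^{-2\kappa n}$.

We first prove that if $I\times J$ is good and $J$ is an $l$-th descendant of $J_*$, then
\begin{equation}\label{eq:local}
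\iint_{I\times J}|U_l|^2\le K\sum_{j\ge0}e^{-j}\iint_{I\times J}|V_{l+j}|^2,\qquad K=\Lambda^{C(A)} .
\end{equation}
For $\xi,\xi'\in I$, let $z$ be the mean over $J$ of $h=e^{i(\Phi(\xi',\cdot)-\Phi(\xi,\cdot))}$. The martingale difference of $h$ of index $l+j$ is bounded by $Ae^{-j}$. By orthogonality of martingale differences, we have on $J$
\[
|U_l(\xi')-zU_l(\xi)|\le A\,Y(\xi),\qquad
Y(\xi)=\sum_{j\ge0}e^{-j}\Big(\frac1{\nu(J)}\int_J|V_{l+j}(\xi,\cdot)|^2\Big)^{1/2}.
\]
Exchanging $\xi$ and $\xi'$ replaces $z$ by $\bar z$. The two inequalities give
\begin{equation}\label{eq:z}
(1-|z|^2)\,|U_l(\xi)|\le A\,(Y(\xi)+Y(\xi')).
\end{equation}
Choose points with $|\Phi[\xi_1,\xi_2;\eta_1,\eta_2]|\ge1/(2A)$. Given $\xi\in I$, there is $i\in\{1,2\}$ with $|\Phi[\xi,\xi_i;\eta_1,\eta_2]|\ge1/(4A)$. Take $j=j(A)$ with $3Ae^{-j}\le1/(8A)$. Let $\xi',\eta,\eta'$ range over the $j$-th descendants containing $\xi_i,\eta_1,\eta_2$. Then $1/(8A)\le|\Phi[\xi,\xi';\eta,\eta']|\le1$.

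Now $1-|z|^2$ is half the mean of $|h(\eta)-h(\eta')|^2$ over $J\times J$. Hence $1-|z|^2\ge\Lambda^{-C(A)}$ for a set of $\xi'\in I$ of relative measure at least $\Lambda^{-C(A)}$. We square \eqref{eq:z}, average over this set, and integrate in $\xi$. This gives \eqref{eq:local}.

Let $\mathcal G_l$ be the union of the good rectangles whose second side is an $l$-th descendant. Let $n_l(\xi,\eta)$ be the minimum of $\#\{j\le l:(\xi',\eta)\in\mathcal G_j\}$, over $\xi'$ in the cube of $\cP_{J_l(\eta)}$ that contains $\xi$. Put $n_{-1}=0$. The function $n_l$ is constant on each rectangle $I\times J_l$ with $I\in\cP_{J_l}$. Since $\cP_{J_{l-1}}$ refines $\cP_{J_l}$, we have $n_l\le n_{l-1}+\mathbf 1_{\mathcal G_l}$. So the weights $w_l=e^{-2\kappa n_l}$ satisfy
\[
w_{l-1}\le w_l\big(1+(e^{2\kappa}-1)\mathbf 1_{\mathcal G_l}\big),\qquad w_l\le e^{2\kappa j}w_{l+j}.
\]
By orthogonality and \eqref{eq:local},
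\begin{multline*}
\iint w_{l-1}|U_l|^2\le\iint w_l|U_{l+1}|^2-\iint w_l|V_l|^2\\
+(e^{2\kappa}-1)K\sum_{j\ge0}e^{(2\kappa-1)j}\iint w_{l+j}|V_{l+j}|^2 .
\end{multline*}
We sum over $l\ge0$, noting that $\sum_l\iint|V_l|^2\le1$. If $\kappa$ is a small multiple of $1/K$, the last terms are absorbed by the negative ones. Since $|U_l|\le1$ and $n_l\ge n$ for large $l$, we get $\iint|U_0|^2\le e^{-2\kappa n}$.
\end{proof}

\subsection{Polynomials along a sequence of contractions}

When the flow is not conformal, $\Omega$ may drop by a large factor from one generation to the next. It could then skip the scale at which good rectangles occur. The following lemma shows that such drops account for a small part of the total decrease. Its proof is a discrete higher integrability argument, in the spirit of Gehring's lemma \cite{Geh}.

Let $g_0,g_1,\dots$ be smooth self-maps of a fixed ball of $\R^{d-1}$ centred at $0$. Assume that they are bounded in $C^\infty$, fix $0$, and satisfy $e^{-L_1}|v|\le|dg_k\,v|\le e^{-2}|v|$ everywhere. Put $G_k=g_0\circ\dots\circ g_{k-1}$.

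\begin{lem}\label{lem:jets}
Let $K\ge1$ and $\eps>0$. There are an integer $q\ge K$, a norm $|\cdot|$ on the $q$-jets at $0$ modulo constants, a ball $B$ centred at $0$, and a constant $C$, all depending only on $K$, $\eps$ and the bounds above, with the following property. There are numbers $1\le\ell_k\le C$ and $t_k\ge0$ such that, for every real polynomial $Q$ of degree at most $K$, with $|Q|_k=|Q\circ G_k|$:
\begin{enumerate}
\item[(a)] $e^{-\ell_k}|Q|_k\le|Q|_{k+1}\le e^{-1}|Q|_k$;
\item[(b)] $\sup_B|\partial^j(Q\circ G_k)|\le Ce^{t_k}|Q|_k$ for $1\le j\le q+1$;
\item[(c)] $t_n\le\sum_{k<n,\ t_{k+1}>0}\ell_k\le\eps n$ for all $n$.
\end{enumerate}
\end{lem}

\begin{proof}
The integer $q$ is chosen at the end, and constants $C_K$ do not depend on it. After a dilation by a factor depending on $q$, the $g_k$ act on the unit ball $B$, and their derivatives of orders $2$ to $q+1$ are as small as we wish.

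Let $\mathcal J$ be the space of $q$-jets modulo constants, with $|f|^2=\sum_{j=1}^q|\partial^jf(0)|^2$, using Euclidean tensor norms. Let $V\subset\mathcal J$ be the subspace of polynomials of degree at most $K$, and put $R=\dim V$. The space $\mathcal J$ is orthogonally graded by degree, and $\bigwedge^R\mathcal J$ by total degree. In both, let $\pi_j$ be the projection on the degrees at most $j$.

Composition with $g_k$ induces an operator $A_k$ on both spaces, which does not lower degrees. It is as close as we wish to the operator induced by $dg_k(0)$. The latter preserves the degree, and its singular values in degree $j$ lie in $[e^{-L_1j},e^{-2j}]$. We can therefore arrange that, on both spaces,
\begin{equation}\label{eq:graded}
|\pi_jA_kv|\ge\tfrac12e^{-L_1j}|\pi_jv|,\qquad|(1-\pi_{j-1})A_kv|\le2e^{-2j}|v|,\qquad1\le j\le Rq .
\end{equation}

\emph{The effective degree.} Let $v_0$ span $\bigwedge^RV$. It is homogeneous, of a degree $j_0$ that depends only on $K$ and $d$. Put $v_{k+1}=A_kv_k$, and let $D_k\ge j_0$ be the least $j$ with $|\pi_jv_k|\ge\frac12|v_k|$. By \eqref{eq:graded}, $|v_{k+1}|\le4e^{-2D_{k+1}}|v_k|$. For $j\ge j_0$ put
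\[
h_j(k)=\log^+\frac{|v_k|}{2|\pi_jv_k|},
\]
which vanishes for $j\ge D_k$. Write $D=D_{k+1}$. For $j_0\le j<D$, \eqref{eq:graded} gives
\[
h_j(k+1)\le h_j(k)+L_1j-2D+3 .
\]
Set $\delta=2/(L_1+5)<1$ and $h(k)=\sum_{j\ge j_0}j^{\delta-1}h_j(k)$. Then
\[
h(k)-h(k+1)\ge2D\,\frac{D^\delta-j_0^\delta}\delta-(L_1+3)D^{1+\delta}\ge D^{1+\delta}-C_K .
\]
Since $h\ge0$ and $h(0)=0$, we conclude that
\begin{equation}\label{eq:gehring}
\sum_{k<n}D_k^{1+\delta}\le C_Kn .
\end{equation}

\emph{Proof of \textup{(a)}.} The upper bound is \eqref{eq:graded} with $j=1$. Let $f$ be the jet of $Q\circ G_k$, normalized by $|f|=1$. We can write $v_k=f\wedge v'$ with $|v'|=|v_k|$. The part of $f$ of degree larger than $D_k$ does not contribute to $\pi_{D_k}v_k$. Hence $|\pi_{D_k}f|\ge\frac12$, and $|A_kf|\ge\frac14e^{-L_1D_k}$. So (a) holds with $\ell_k=L_1D_k+2$.

\emph{Proof of \textup{(b)}.} Let $T_k=\sup_B|\partial^{q+1}(Q\circ G_k)|$, so that $T_0=0$. By Taylor's formula, the derivatives of $Q\circ G_k$ of orders $1$ to $q$ are $O(T_k+|Q|_k)$ on $B$. In the chain rule for $\partial^{q+1}(Q\circ G_k\circ g_k)$, they are multiplied by derivatives of $g_k$ of order at least $2$. With a suitable dilation we thus have $T_{k+1}\le e^{-2q}\max(T_k,|Q|_k)$. Define
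\[
t_0=0,\qquad t_{k+1}=\max(0,\ t_k+\ell_k-2q).
\]
By (a) and induction, $T_k\le e^{t_k}|Q|_k$. This gives (b).

\emph{Proof of \textup{(c)}.} Let $E=\{k<n:t_{k+1}>0\}$ and $\Sigma=\sum_{k\in E}\ell_k$. Clearly $t_n\le\Sigma$. The sum of $\ell_k-2q$ over each maximal interval of $E$ is positive, so $\#E\le\Sigma/(2q)$. H\"older's inequality and \eqref{eq:gehring} give $\Sigma^{1+\delta}\le C_Kn(\#E)^\delta$. Hence $\Sigma\le C_Kq^{-\delta}n$, and we take $q$ large.
\end{proof}

\subsection{The mixed derivative of the distance}

Put $\cD(x,y)=\|\nabla_x\nabla_yr\|$. This symmetric function is the norm of the differential of the map that sends $y$ to its direction at $x$. By comparison of Jacobi fields, $e^{-Cr}\le\cD\le Ce^{-r}$ for $r\ge1$. Also, $\cD$ changes by a bounded factor when $x$ or $y$ moves a bounded distance along the geodesic through them.

\begin{lem}\label{lem:cliff}
For all $R,\eps>0$ there is $\eps'>0$ such that, when $r=r(x,y)$ is large,
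\[
\sup_{B(x,R)\times B(y,R)}\cD\ \le\ e^{\eps r}\sup_{B(x,e^{-\eps'r})\times B(y,e^{-\eps'r})}\cD .
\]
\end{lem}

\begin{proof}
By symmetry, it suffices to prove the analogous statement in the variable $y$ with $x$ fixed, and to apply it twice. Consider the spheres $S_k$ of centre $x$ and radius $r_0+Lk$, where $1\le r_0<1+L$ is chosen so that $y\in S_n$ for some $n$. They have bounded geometry, by Lemma \ref{lem:der}. In normal coordinates centred on the ray through $y$, the radial projections $g_k:S_{k+1}\to S_k$ satisfy the hypotheses of Lemma \ref{lem:jets}. Moreover $\cD(x,\cdot)\asymp|dG_k|$ on $S_k$.

Apply that lemma, with $K=1$, to the coordinate functions. For some bounded $j$, the radial projection of $B(y,R)$ to $S_{n-j}$ lies in $B$. By (b), (c) and (a),
\[
\sup_{B(y,R)}\cD(x,\cdot)\le Ce^{\eps n}\max_{1\le i\le q}|\partial^iG_n(0)| .
\]
All derivatives of $G_n$ are bounded independently of $n$, by Lemma \ref{lem:der}. Taylor's formula of order $q'>q$, and the equivalence of norms on polynomials, give for small $\delta$
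\[
\delta^q\max_{1\le i\le q}|\partial^iG_n(0)|\le C_{q'}\Big(\sup_{|v|\le\delta}|dG_n(v)|+\delta^{q'}\Big).
\]
Take $\delta=e^{-\eps r/q}$, and $q'$ so large that $\delta^{q'}\le e^{-Cr}\le|dG_n(0)|$. The total loss is $Ce^{2\eps r}$. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The main estimate: proof of Proposition \ref{prop:canc}}

We cover $\supp f_1\times\supp f_2$ by disjoint rectangles $I_*\times J_*$, and show that Lemma \ref{lem:tree} applies on each of them with $n\ge c\log\lambda$.

\subsubsection{A smooth model for the phase}

For a cube $I$ of generation $k$, consider the point at distance $Lk$ from $o$ in the direction of the centre of $I$. Let $B_I\subset X$ be the ball of a large fixed radius $R_1$ around this point. For $I,J$ of the same large generation and at distance at least $c_0/2$, put $\cD(I,J)=\sup_{B_I\times B_J}\cD$.

Each point of $\supp f_1\times\supp f_2$ lies in a first such rectangle $I_0\times J_0$ with
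\[
\cD(I_0,J_0)\le\lambda^{-2/3}.
\]
These rectangles are disjoint, and their generations $k_0$ satisfy $k_0\asymp\log\lambda$. Fix one of them, with centres $\xi_0,\eta_0$. From now on, generations are counted from $k_0$.

For $k\ge0$, let $H_k$ be the horosphere centred at $\eta_0$ that crosses the geodesic $(\eta_0,\xi_0)$ on the side of $\xi_0$, at distance $L(k_0+k)-L_0$ from the point nearest to $o$. Let $u_k(\xi)$ be the intersection of the geodesic $(\eta_0,\xi)$ with $H_k$, and put $u=u_0$. We choose the constant $L_0$ so that $u(I_0)$ lies in a small normal coordinate ball of $H_0$, and then take $R_1$ large. If $I\subset I_0$ has generation $k$, then $u_k(I)$ has bounded diameter and contains a ball of fixed radius. It follows that if $I$ has generation $k+j$, then
\begin{equation}\label{eq:cubes}
\operatorname{diam}u_k(I)\le Ce^{-2j},\qquad u_k(I)\text{ contains a ball of radius }ce^{-L_1j}.
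\end{equation}
We define $H'_k$ and $v(\eta)\in H_0'$ in the same way, exchanging the two sides.

Let $r_\xi$ be the Busemann function of $\xi$ that vanishes at $o$. We claim that on $I_0\times J_0$,
\begin{equation}\label{eq:model}
\theta(\xi,\eta)=r_\xi(u(\xi))+r(u(\xi),v(\eta))+r_\eta(v(\eta))+O(\lambda^{-4/3}).
\end{equation}
By comparison with the hyperbolic plane, a path made of two geodesics meeting at an angle $\pi-\vartheta$ is longer than the geodesic with the same ends by at most $-2\log\cos(\vartheta/2)=O(\vartheta^2)$. The ray from $u(\xi)$ to $\eta_0$ meets $B_{J_0}$, which contains $v(\eta)$. So the directions from $u(\xi)$ to $\eta_0$ and to $v(\eta)$ differ by $O(\lambda^{-2/3})$. This gives $r_\xi(v)=r_\xi(u)+r(u,v)+O(\lambda^{-4/3})$. Similarly, the rays from $v(\eta)$ to $\xi_0$ and to $\xi$ both meet $B_{I_0}$. This gives $\theta(\xi,\eta)=r_\xi(v)+r_\eta(v)+O(\lambda^{-4/3})$, and \eqref{eq:model} follows.

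\subsubsection{A polynomial phase}

The parents of $I_0$ and $J_0$ satisfy $\cD>\lambda^{-2/3}$. By Lemma \ref{lem:cliff}, there is $0<\eps_1\le\frac1{100}$ with the following property: every product of two balls of radius $\lambda^{-\eps_1}$, in the coordinate balls of $H_0$ and $H_0'$, contains a point where
\[
\|\partial_u\partial_vr\|\ge\lambda^{-7/10}.
\]
To pass from balls of $X$ to balls of the horospheres, we slide the two points given by the lemma along the geodesic joining them. This geodesic is almost orthogonal to $H_0$ and $H_0'$, and $\nabla_x\nabla_yr$ vanishes in its direction.

Let $m=\lfloor\eps_2\log\lambda\rfloor$. By \eqref{eq:cubes}, we can fix $0<\eps_2\le\frac18$ so that the images under $u$ and $v$ of the cubes of generation $2m$ contain balls of radius $\lambda^{-\eps_1}$. Cut $I_0\times J_0$ into rectangles $I_*\times J_*$ of generation $m$, and fix one.

The sets $u(I_*)$ and $v(J_*)$ have diameter $O(e^{-2m})$. By Lemma \ref{lem:der}, $\lambda r(u,v)$ agrees on their product, up to $O(\lambda^{-1})$ in $C^2$, with a Taylor polynomial $\Psi(u,v)$. The degree $K$ of $\Psi$ is fixed, and its coefficients are $O(\lambda)$. Put
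\[
\Phi(\xi,\eta)=\Psi(u(\xi),v(\eta)).
\]
By \eqref{eq:model}, $\lambda\theta=\Phi+O(\lambda^{-1/3})$ up to functions of one variable, which we absorb into $f_1$ and $f_2$. By the equivalence of norms on polynomials,
\begin{equation}\label{eq:big}
\Omega(I,J)\ge c\lambda^{\frac3{10}-2\eps_1}\ge\lambda^{1/4}
\end{equation}
for all $I\subset I_*$ and $J\subset J_*$ of generation at most $2m$.

\subsubsection{Counting good rectangles}

Fix $(\xi,\eta)\in I_*\times J_*$. Let $I_k\ni\xi$ and $J_l\ni\eta$ be the cubes of generations $k$ and $l$. On $H_k$ we take coordinates centred at $u_k(\xi)$: a translate of the fixed chart if $k=0$, and normal coordinates otherwise. We apply Lemma \ref{lem:jets} to the projections $H_{k+1}\to H_k$, with our $K$ and with some $\eps\le1$ to be chosen.

There are $j_1$, $C$ and $c_j>0$, depending on $\eps$, such that for $j\ge j_1$ and all $Q$ of degree at most $K$,
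\begin{align}
\osc_{I'}Q\circ u&\le Ce^{t_k-2j}|Q|_k&&\text{if }I'\subset I_{k+j_1}\text{ has generation }k+j,\label{eq:up}\\
\osc_{I_{k+j}}Q\circ u&\ge c_j|Q|_k&&\text{if }t_k=0.\label{eq:low}
\end{align}
The first bound follows from (b) and \eqref{eq:cubes}. For the second, note that when $t_k=0$, the functions $Q\circ G_k/|Q|_k$ lie, modulo constants, in a fixed bounded subset of $C^{q+1}(B)$. Their $q$-jets at $0$ have norm one. So there is a fixed smaller ball $B'$ centred at $0$ on which their $q$-jets are bounded below. By compactness in $C^q$, their oscillation on balls of a given radius inside $B'$ is bounded below. We choose $j_1$ so that $u_k(I_{k+j_1})\subset B'$, and use \eqref{eq:cubes}.

We first use these bounds on the side of $\eta$, with $\eps=\frac18$. By (c), at least $m/2$ integers $l\in[m,2m]$ have $t_{l-j_1}=0$ on that side. For these $l$, and for every $j$-th descendant $J'$ of $J_l$,
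\begin{equation}\label{eq:J}
\osc_{J'}Q\circ v\le C_1e^{-2j}\osc_{J_l}Q\circ v\qquad\text{for all }Q.
\end{equation}
We keep a set $\cS$ of at least $c_*m$ such integers, spaced so that $\osc_{J_{l'}}Q\circ v\le e^{-1}\osc_{J_l}Q\circ v$ whenever $l<l'$ belong to $\cS$. The constants $C_1$ and $c_*\le1$ are now fixed.

On the side of $\xi$ we take $\eps=c_*\eps_2/16$. For $l\in\cS$ put
\[
F(k,l)=\log\sup_{\eta',\eta''\in J_l}\big|\Psi(\cdot,v(\eta'))-\Psi(\cdot,v(\eta''))\big|_k .
\]
By (a), $F$ decreases by an amount between $1$ and $\ell_k$ when $k$ increases to $k+1$. It also decreases by at least $1$ from one element of $\cS$ to the next. Indeed $|\cdot|_k$ is a supremum of linear forms, and each of them applied to $\Psi(\cdot,v)$ is a polynomial in $v$.

We have $F(0,l)\le\log\lambda+C$. For $k\le m$ we have $t_k\le\frac18\log\lambda$, so \eqref{eq:big} and \eqref{eq:up} give $F(k,l)>0$. Hence the least $k=k(l)$ with $F(k,l)\le0$ satisfies
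\[
m<k\le2\log\lambda,\qquad-\ell_{k-1}<F(k,l)\le0 .
\]
In particular, a given $k$ equals $k(l)$ for at most $\ell_{k-1}+1\le2\ell_{k-1}$ elements $l\in\cS$. By (c), at most $4\eps\log\lambda$ elements of $\cS$ have $t_{k(l)}>0$. Thus at least $c_*m/2$ of them have $t_{k(l)}=0$.

Take such an $l$ and put $k=k(l)$. Since $-C\le F(k,l)\le0$, the bounds \eqref{eq:up} and \eqref{eq:low} give, for $j\ge j_1$,
\[
\Omega(I_{k+j},J_l)\ge c'_j>0,\qquad\Omega(I',J_l)\le Ce^{-2j}\quad\text{if }I'\subset I_{k+j_1}\text{ has generation }k+j .
\]
Set $\eps_0=\min(1,c'_{j_1}/2)$. The cube of $\cP_{J_l}$ containing $\xi$ is then $I_{k+j}$, for some $j$ with $j_1<j\le C$. By the last display and \eqref{eq:J}, the rectangle $I_{k+j}\times J_l$ is good. The constants $\eps_0$ and $A$ depend only on $M$ and $c_0$.

Every point of $I_*\times J_*$ therefore lies in at least $c_*m/2\ge c\log\lambda$ good rectangles. We apply Lemma \ref{lem:tree} and sum over the disjoint rectangles $I_*\times J_*$. The integral in Proposition \ref{prop:canc} is bounded by $\lambda^{-c\Lambda^{-C}}+C\lambda^{-1/3}$, which completes the proof.\qed

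\appendix
\section{Derivatives of the distance function}\label{app}

We prove Lemma \ref{lem:der}. On $\{r\ge1\}$, the Hessian $S=\nabla_x^2r$ is bounded, vanishes on $N$, and is at least $1$ on $N^\perp$. Let $k\ge3$, assume that the $x$-derivatives of orders $1$ to $k-1$ are bounded, and put $T=\nabla_x^kr$. Commuting covariant derivatives only produces curvature terms of lower order, which are bounded.

Differentiating $|\nabla r|^2=1$ exactly $k-1$ times shows that every contraction of $T$ with $N$ is bounded. Differentiating it $k$ times gives
\[
\nabla_NT+\sum_{i=1}^kT(\dots,S\,\cdot_i,\dots)=O(1).
\]
Hence $N|T|^2\le-|T|^2+C$. Since $T$ is bounded on $\{r=1\}$ by cocompactness, it is bounded on $\{r\ge1\}$. The pure $y$-derivatives are bounded by symmetry. The mixed ones are then bounded by interior elliptic estimates for $\Delta_x^n+\Delta_y^n$.

For $1\le s\le r-1$, the point $\zeta(x,y,s)$ minimizes $z\mapsto r(x,z)+r(z,y)+(r(z,y)-s)^2$, and the Hessian there is at least $2$. The implicit function theorem bounds all derivatives of $\zeta$. For the remaining values of $s$, we use $\zeta=\exp_y(-s\nabla_yr)$ or $\zeta=\exp_x((s-r)\nabla_xr)$. Comparison of Jacobi fields gives $|\nabla_x\zeta|\le Ce^{s-r}$. By interpolation, all derivatives of $\nabla_x\zeta$ are $O(e^{(s-r)/2})$.

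Finally,
\[
\log\Theta(x,y)=\log\Theta(\zeta(x,y,1),y)+\int_1^r(\Delta r_y)(\zeta)\,ds,\qquad\int_y^xa=\int_0^ra(\zeta)\,ds .
\]
So all derivatives of $\log\Theta$ and $\log b$ that involve $x$ are bounded. The others are bounded by symmetry.

The bounds on $r$ pass to the limit and hold for Busemann functions. The proof also applies to the signed distance to a complete geodesic of a surface. In that case all derivatives are bounded on $\{|r|\le1\}$ by bounded geometry, and outside this strip the Hessian of $|r|$ is at least $\tanh1$ on $N^\perp$.

\end{document}
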